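\documentclass[10pt,a4paper]{article}

\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{remark}[definition]{Remark}

\newenvironment{proof*}{\smallskip\par\noindent\emph{Proof. }\ignorespaces}{\hfill$\Box$\smallskip\par}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\fp}{\operatorname{f.p.}}
\newcommand{\gH}{g_{\mathbb{H}}}

\title{\textbf{Static black hole solutions of the semi-classical Einstein-Klein-Gordon system}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the semi-classical Einstein-Klein-Gordon system in four dimensions, with a negative cosmological constant, has black hole solutions. The renormalised stress tensor is not approximated and the order of the equation is not reduced. The solutions are real analytic and asymptotically anti-de Sitter, they have a static bifurcate Killing horizon, and the field is in the Hartle-Hawking-Israel state of the self-consistent metric. The equation holds in both exterior regions, on the horizon and in a collar behind it.

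We obtain such a solution near every Schwarzschild-anti-de Sitter black hole, except the one of minimal temperature, whenever $G_N\hbar$ is small enough. The mass and the curvature coupling $\xi$ of the field only need to satisfy the strict Breitenlohner-Freedman bound. The renormalisation constants are arbitrary, apart from one excluded hyperplane when $\xi=\frac16$. For $\xi=\frac16$ and a half-space of renormalisation constants the solution is locally unique, and it exists near every non-degenerate static vacuum black hole, without any spatial symmetry. In all cases the perturbative back-reaction series is the asymptotic expansion of the exact solutions, to all orders in $\hbar$.
\end{abstract}

\section{Introduction}

A black hole radiates at its Hawking temperature, so it can only be in equilibrium with a quantum field which has the same temperature. For a free scalar field on a fixed static black hole this equilibrium is described by the Hartle-Hawking-Israel (HHI) state \cite{HH,Israel}. Its uniqueness was proved by Kay and Wald \cite{KW} and its existence by Sanders \cite{Sanders2015}, see also \cite{Gerard}. The radiation carries energy, however, and it deforms the spacetime. A true equilibrium should therefore solve the semi-classical Einstein equation
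\begin{equation}\label{eq:SEE}
G_{ab}+\Lambda g_{ab}=\epsilon\,\langle T^{\mathrm{ren}}_{ab}\rangle_{\omega}\,,\qquad \epsilon:=8\pi G_N\hbar\,,
\end{equation}
where $\omega$ is the HHI state of the unknown metric $g$. An infinite heat bath is incompatible with asymptotic flatness. The natural setting is that of Hawking and Page \cite{HP}, where $\Lambda<0$ and the geometry itself confines the radiation.

Rigorous existence results for (\ref{eq:SEE}) have mostly concerned cosmology \cite{Pinamonti,PS,GS,MPS}. Sanders \cite{Sanders2022} determined all symmetric solutions on Einstein's static universe, where the equation reduces to two numerical conditions on the state. Ju\'arez-Aubry \cite{JA} and Ju\'arez-Aubry and Modak \cite{JAM} studied static and conformally static spacetimes as constrained initial value problems. Conjectures on the general initial value problem can be found in \cite{JKMS}. The linearised equation around Minkowski space was derived by Horowitz \cite{Horowitz} and has recently been analysed rigorously in \cite{GMMPS}.

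For black holes the usual procedure goes back to York \cite{York}. One computes or approximates the stress tensor on the classical background and solves the linearised Einstein equation with this source, see e.g.\ \cite{TB} for the anti-de Sitter case. Exact solutions are known in lower dimensional models, such as the holographic one of \cite{EFW}. In four dimensions self-consistent black holes are expected to exist (cf.\ \cite{FT}), but we know of no proof. The obstacle is that the right-hand side of (\ref{eq:SEE}) is a non-local and non-linear function of the metric which involves slightly more than four derivatives. It dominates the Einstein tensor at short distances, however small $\epsilon$ may be, so York's procedure cannot simply be iterated to convergence. When $\xi\neq\frac16$ there is a second obstacle: the linearised equation has a tachyonic mode near the Planck scale, for all values of the renormalisation constants.

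In this paper we will overcome both obstacles and construct exact black hole solutions of (\ref{eq:SEE}). We consider a real scalar field with
\begin{equation}\label{eq:KG}
(-\Box+m^2+\xi R)\phi=0\,,\qquad m\ge0\,,\quad\xi\in\mathbb{R}\,,
\end{equation}
and we choose the unit of length so that $\Lambda=-3$. After a Wick rotation the stress tensor of the HHI state becomes a function $T[g]$ of a Riemannian metric. Our main tool is an exact decomposition
\[
T[g]=-\mathcal{F}_g\,(G-3g)+N[g]\,.
\]
Here $\mathcal{F}_g$ is an explicit operator built from functions of the Laplacian of $g$. The remainder $N$ is a holomorphic function of the metric which needs only slightly more than \emph{two} derivatives. By inverting $1+\epsilon\mathcal{F}_g$ we turn (\ref{eq:SEE}) into a fixed point problem without loss of derivatives. The idea of inverting the logarithmic leading term was used in cosmology in \cite{MPS}. At the linear level our decomposition reflects the form factors of \cite{Horowitz,BV} and the pseudodifferential nature of the Hessian of a zeta function \cite{Okikiolu}. The new ingredient is the control of the full non-linear remainder.

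In Section \ref{sec:BH} we describe the classical black holes and their Wick rotation. Section \ref{sec:Laplace} collects estimates for functions of the Laplace operator, which we use in Section \ref{sec:stress} to prove the decomposition. In Section \ref{sec:SEE} we solve the Riemannian equation (Theorem \ref{thm:main}). In Section \ref{sec:properties} we show that the solutions are real analytic and we continue the metric and the state across the horizon, which gives our main result, Theorem \ref{thm:BH}. Section \ref{sec:discussion} lists what remains open. Two computations are deferred to the appendices.

\section{Static black holes and their Wick rotation}\label{sec:BH}

Let $X$ be the interior of a compact connected four-manifold with boundary, and let $\rho>0$ be a boundary defining function. A Riemannian metric $g_0$ on $X$ is called Poincar\'e-Einstein when $\rho^2g_0$ extends to a smooth metric up to the boundary and $\Ric(g_0)=-3g_0$. Such a metric is complete and has bounded geometry, i.e.\ the injectivity radius is positive and all derivatives of the curvature are bounded. The function $-\log\rho$ differs from the distance to a fixed point by a bounded amount, so
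\begin{equation}\label{eq:rho}
\rho(x')\le C\rho(x)e^{d(x,x')}\,.
\end{equation}
We write $C^s$ for the uniform H\"older spaces of complex tensor fields, with norm $\|\cdot\|_s$, and we set $C^s_\delta:=\rho^\delta C^s$. Exponents denoted by $s$, $s'$, $s_*$ or $s+\theta$ are always positive and non-integer. For any metric $g$ we set
\[
A:=-\Box=-g^{ab}\nabla_a\nabla_b\,,\qquad P^0:=A+\xi R\,,\qquad P:=P^0+m^2\,,\qquad E:=G-3g\,,
\]
where $A$ may act on tensors of any type. We indicate the metric when necessary.

Let $\Delta_L$ be the Lichnerowicz Laplacian of $g_0$ on symmetric two-tensors. One calls $g_0$ \emph{non-degenerate} when $\Delta_L+6$ has no kernel in $L^2$. By Theorem C and Propositions D and E of \cite{Lee}, the maps
\begin{equation}\label{eq:Lee}
\Delta_L+6:\ C^{s+2}_\delta\to C^s_\delta\quad\text{(symmetric two-tensors)},\qquad
A+3:\ C^{s+2}_\delta\to C^s_\delta\quad\text{(one-forms)}
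\end{equation}
are then isomorphisms for $0<\delta<3$. Our standing assumption on the field is that, on $L^2(X,g_0)$,
\begin{equation}\label{eq:nu}
\nu^2:=\inf\operatorname{spec}P_{g_0}>0\,,\qquad \nu>0\,.
\end{equation}
The essential spectrum of $A$ on functions is $[\frac94,\infty)$ \cite{Lee}. Hence (\ref{eq:nu}) implies that $P\ge\nu^2$ also on the hyperbolic space $(\mathbb{H}^4,\gH)$.

\begin{definition}
A Poincar\'e-Einstein manifold $(X,g_0)$ is a \emph{static black hole} when $X=\mathbb{R}^2\times\mathcal{B}$ for a closed surface $\mathcal{B}$ and $g_0$ is invariant under the action of $O(2)$ on $\mathbb{R}^2$.
\end{definition}
Einstein metrics are real analytic in harmonic coordinates \cite{DK}, and we give $X$ this analytic structure. Using Fermi coordinates we may assume that the product decomposition is analytic near the axis $\{0\}\times\mathcal{B}$. Put $w:=x_1^2+x_2^2$. Every analytic $O(2)$-invariant metric has the form $g=a\,(\mathrm{d}x_1^2+\mathrm{d}x_2^2)+\mathsf{h}$, where the function $a$ and the tensor $\mathsf{h}$ live on the space $\{w\ge0\}\times\mathcal{B}$ and are analytic at $w=0$. They therefore extend to $w>-w_0$ for some $w_0>0$. Setting $x_2=-ix_0$ we obtain the \emph{Wick rotation} of $g$,
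\begin{equation}\label{eq:Wick}
M:=\{(x_0,x_1)\mid w=x_1^2-x_0^2>-w_0\}\times\mathcal{B}\,,\qquad g^L:=a\,(\mathrm{d}x_1^2-\mathrm{d}x_0^2)+\mathsf{h}\,.
\end{equation}
The boost $\partial_t=x_1\partial_0+x_0\partial_1$ is a Killing field with the bifurcate horizon $w=0$ and surface gravity $1$. The set $w>0$ consists of two static exterior regions. In the right one, $t$ is related to the polar angle of $\mathbb{R}^2$ by $\vartheta=-it$.

The main example is the Schwarzschild-anti-de Sitter metric with horizon radius $r_+>0$,
\begin{equation}\label{eq:SAdS}
g_0=\frac{4V}{V'(r_+)^2}\mathrm{d}\vartheta^2+\frac{\mathrm{d}r^2}{V}+r^2g_{\mathbb{S}^2}\,,\qquad
V(r)=r^2+1-\frac{2\mathsf{M}}{r}\,,\qquad V(r_+)=0\,.
\end{equation}
Its isometry group is $O(2)\times O(3)$. In the usual normalisation of time its Hawking temperature is $(1+3r_+^2)/(4\pi r_+)$. By Theorem A of \cite{CDK} it is non-degenerate unless $r_+=1/\sqrt3$, where the temperature is minimal. We check in Appendix \ref{app:radial} that $\nu^2=\frac94+m^2-12\xi$ in this case, so (\ref{eq:nu}) is the strict Breitenlohner-Freedman bound.

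The analogous black holes with horizons of genus $\ge1$ are all non-degenerate \cite{CDK}. Perturbing the conformal boundary of any of these non-degenerate examples gives an infinite dimensional family of static black holes, in general without spatial symmetry \cite{ACD,CDK}. These are Poincar\'e-Einstein in our sense by \cite{CDLS}. Both non-degeneracy and (\ref{eq:nu}) persist under small perturbations.

We will need to compare $g_0$ with $\gH$ on large balls. If $C_1$ is large and $L_x:=|\log\rho(x)|-C_1$, then for $x$ near the boundary the ball $B_{L_x}(x)$ can be identified with a subset of $\mathbb{H}^4$ in such a way that
\begin{equation}\label{eq:hyp}
\|g_0-\gH\|_{C^j(B_n(x))}\le C_j\left(\rho(x)e^n\right)^p\,,\qquad n\le L_x\,,
\end{equation}
with $p=1$. Indeed, by (\ref{eq:rho}) the ball $B_n(x)$ lies within a coordinate distance $C\rho(x)e^n$ of a boundary point, and freezing the coefficients of $\rho^2g_0$ at that point gives a hyperbolic metric. For (\ref{eq:SAdS}) we may take $p=3$, because deleting the term $2\mathsf{M}/r$ from $V$ gives a locally hyperbolic metric. From now on $p=3$ for (\ref{eq:SAdS}) and $p=1$ otherwise.

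\section{Functions of the Laplace operator}\label{sec:Laplace}

By a \emph{background} $(Y,e)$ we mean Euclidean $\mathbb{R}^4$, or $(X,g_0/\tau)$, or $(\mathbb{H}^4,\gH/\tau)$, where $0<\tau\le1$. These have uniformly bounded geometry, and the constants in this section do not depend on the background. We let $\mathcal{U}^s_\eta$ be the ball of complex symmetric tensors $g$ with $\|g-e\|_s<\eta$. For small $\eta$ the curvature, the volume form and the operator $A$ make sense for such $g$ and depend holomorphically on it. By a \emph{weight} we mean a function $e^{\varphi}$, where $\mathrm{d}\varphi$ is bounded together with all its derivatives. Examples are $\rho^\delta$ and $e^{cd}$, where $d$ is a smoothed distance from a point, with gradient at most $1+\eta$. Only finitely many H\"older exponents will be used at a time, and constants may depend on them.

We write $\Omega:=\{z\in\mathbb{C}\mid|\arg(z+\mu)|<\frac{\pi}{4}\}$, $R_z:=(z-A)^{-1}$ and $\langle z\rangle:=1+|z|$.

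\begin{lemma}\label{lem:calc}
Given $s_*$, the following hold for large $\mu$, small $\eta$ and all $g\in\mathcal{U}^{s_*+2}_\eta$.
\begin{enumerate}
\item For $z\notin\Omega$, $s\le s_*$ and $0\le\theta\le2$,
\begin{equation}\label{eq:res}
\|R_z\|_{s\to s+\theta}\le C\langle z\rangle^{\theta/2-1}\,,\qquad\|AR_z\|_{s+\theta\to s}\le C\langle z\rangle^{-\theta/2}\,.
\end{equation}
\item If $F$ is holomorphic near $\overline\Omega$ and $|F(z)|\le K\langle z\rangle^a$ on $\overline\Omega$, with $-1\le a<1$, then $\|F(A)\|_{s\to s'}\le CK$ for $s'<s-2a$. Here we require $s\le s_*$, but if $s_*>2$ it suffices that $s,s'\le s_*+2$.
\end{enumerate}
All these operators are holomorphic in $g$. The same is true in weighted spaces, with $\mu$, $\eta$ and $C$ depending on the bounds for $\mathrm{d}\varphi$.
\end{lemma}
\begin{proof*}
For $g=e$ and $\theta\in\{0,2\}$, (\ref{eq:res}) is the standard Schauder estimate with a large parameter (cf.\ \cite{Lunardi}, Ch.~3). One patches the resolvents of constant coefficient operators with a uniformly locally finite partition of unity. Lower order terms, including those which arise from conjugation with a weight, are absorbed when $|z|$ is large. Because $\|A_g-A_e\|_{s+2\to s}\le C\eta$, a Neumann series gives the estimates and the holomorphy for general $g$. The other values of $\theta$ follow by interpolation.

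For the second item we use the Dunford calculus \cite{Haase}. When $a<0$ we have $F(A)=\frac{1}{2\pi i}\int_{\partial\Omega}F(z)R_z\,\mathrm{d}z$ and we apply the first estimate in (\ref{eq:res}). When $0\le a<1$ we have
\begin{equation}\label{eq:Dunford}
F(A)=\frac{1}{2\pi i}\int_{\partial\Omega}\frac{F(z)}{z+2\mu}(A+2\mu)R_z\,\mathrm{d}z
=\frac{1}{2\pi i}\int_{\partial\Omega}F(z)\Big(R_z-\frac{1}{z+2\mu}\Big)\mathrm{d}z
\end{equation}
and we apply the second. The larger range of exponents follows by commuting $F(A)$ with the isomorphism $A+2\mu:C^{s+2}\to C^s$.
\end{proof*}
Functions of faster polynomial growth are treated by splitting off powers of $A+2\mu$. The calculus is multiplicative, and it commutes with the trace $\tr=\tr_g$.

The stress tensor at a point depends on the metric everywhere, but distant regions contribute very little. The next definition makes this precise.

\begin{definition}
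Let $U[g]$ be a tensor field which is naturally associated to $g$, i.e.\ it commutes with pull-backs by diffeomorphisms. We call $U$ \emph{quasi-local of order $s$ and rate $c$} when there are $\eta,C>0$ with the following properties.
\begin{enumerate}
\item[(Q1)] For each $x$ the map $g\mapsto U[g](x)$ extends holomorphically to $\mathcal{U}^s_\eta$, and $|U[g](x)|\le C$.
\item[(Q2)] Let $g,g'$ belong to the balls $\mathcal{U}^s_\eta$ of two backgrounds $Y,Y'$. If $L\ge1$ and $\iota:B_L(x)\to Y'$ is an embedding with $\iota^*g'=g$, then $|U[g]-\iota^*U[g']|(x)\le Ce^{-cL}$.
\end{enumerate}
\end{definition}
In (Q2) the map $\iota$ changes lengths by a factor $1+O(\eta)$. It is uniformly of class $C^{s+1}$, by the transformation law of the Christoffel symbols. We will use it to identify $B_L(x)$ with its image. Throughout, $\chi_L$ denotes a cut-off function with uniformly bounded derivatives, which equals $1$ on $B_L(x)$ and is supported in $B_{L+1}(x)$.

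\begin{lemma}\label{lem:shell}
If $U$ is quasi-local of order $s$ and rate $c>0$, and $\|h\|_s$ is small, then
\[
|U[e+h]-U[e]|(x)\le C\sum_{n=0}^{\infty}e^{-cn}\|h\|_{C^s(B_{n+2}(x))}\,.
\]
\end{lemma}
\begin{proof*}
Put $\chi_0:=0$ and $h_n:=(\chi_{n+1}-\chi_n)h$. The function
$\zeta\mapsto(U[e+\chi_nh+\zeta h_n]-U[e+\chi_nh])(x)$ is holomorphic for $|\zeta|\,\|h_n\|_s<\eta/2$. It vanishes at $0$ and it is bounded by $Ce^{-cn}$. By Schwarz' lemma its value at $\zeta=1$ is at most $Ce^{-cn}\|h_n\|_s$. We now sum over $n$, using that $U[e+\chi_nh](x)\to U[e+h](x)$ by (Q2).
\end{proof*}

\begin{lemma}\label{lem:ql}
Let $2<s<3$ and $j,j'\in\{0,1,2\}$.
\begin{enumerate}
\item If $F$ is entire and $F(z)=O(|z|^{-1})$ in the sector $|\arg z|\le\frac{\pi}{3}$, then $\nabla^jF(A)G$ is quasi-local of order $s$ and of every rate.
\item The restriction of $\nabla^j\nabla'^{j'}e^{-P^0}(x,x')$ to the diagonal is quasi-local of order $s$ and of every rate. On the backgrounds $(X,g_0)$ and $(\mathbb{H}^4,\gH)$ the same holds for the kernel of $P^{-1}e^{-P}$, with any rate $c<2\nu$.
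\end{enumerate}
\end{lemma}
\begin{proof*}
When checking (Q2) we may assume that $L$ is large. We set $\chi:=\chi_{L-1}$ and we mark the objects which belong to $g'$ with a prime.

In the first item, (Q1) follows from Lemma \ref{lem:calc} with $s_*=s-2$. The tensor $v_z:=R_zG-\chi R'_zG'$ satisfies
$(z-A)v_z=(1-\chi)G+[A,\chi]R_z'G'$. The right-hand side is bounded in $C^{s-2}$ and vanishes on $B_{L-1}(x)$. Using (\ref{eq:res}) with the weight $e^{cd}$ we find $\|v_z\|_{C^{s'}(B_1(x))}\le Ce^{-cL}\langle z\rangle^{(s'-s)/2}$ for $2<s'<s$. Integration against $F$ gives (Q2).

For the second item we first consider $P^{-1}e^{-P}=F(P)^2$, where $F(z)=z^{-1/2}e^{-z/2}$. We use the method of Combes and Thomas \cite{CT}. Let $0<c'<\nu$. For $g=e$ and small $\eta$ the numerical range of $e^{\pm c'd}Pe^{\mp c'd}$ on $L^2$ has real part at least $\nu^2-c'^2(1+\eta)^2>0$. It therefore lies in a sector with a positive vertex and a half-angle less than $\frac\pi2$. Outside a slightly larger sector of this kind, the resolvent $R_z=(z-P)^{-1}$ is thus uniformly bounded from $e^{\pm c'd}L^2$ to $e^{\pm c'd}H^2$. By a Neumann series this persists, holomorphically, for $g\in\mathcal{U}^s_\eta$. Since $F$ decays exponentially in the sector, all $P^lF(P)$ are bounded on $e^{\pm c'd}L^2$.

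Interior $L^q$ and Schauder estimates give
\begin{equation}\label{eq:interior}
\|u\|_{C^2(B_1(x))}\le C\sum_{l=0}^3\|P^lu\|_{L^2(B_2(x))}\,.
\end{equation}
Hence $(\nabla^jF(P)u)(x)=\int k_ju\,\mathrm{dvol}_g$, where $k_j$ is holomorphic in $g$ and $\|e^{c'd}k_j\|_{L^2}\le C$. For real $g$ the tensor in question equals $\int k_j\otimes k_{j'}\,\mathrm{dvol}_g$. This formula proves (Q1).

If $u$ is supported in $B_{L-1}(x)$, then $v_z:=R_zu-\chi R_z'u$ solves $(z-P)v_z=[P,\chi]R'_zu$. The commutator is supported at a distance of about $L$ from $x$. Applying the weighted resolvent bound once with each sign we get $\|v_z\|_{L^2(B_2(x))}\le Ce^{-2c'L}\|e^{c'd}u\|_{L^2}$. (The distortion of distances by $\iota$ only changes $c'$ by $O(\eta)$.) We integrate against $z^lF(z)$ and use (\ref{eq:interior}) to find
\[
\|e^{-c'd}(k_j-k_j')\|_{L^2(B_{L-1}(x))}\le Ce^{-2c'L}\,.
\]
The integrals of $k_j\otimes k_{j'}$ and $k'_j\otimes k'_{j'}$ over $B_{L-1}(x)$ thus differ by $O(e^{-2c'L})$. Their integrals over the complements are $O(e^{-2c'L})$ too. This proves (Q2).

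For $e^{-P^0}$ we take $F(z)=e^{-z/2}$. The vertex of the sector may now be negative, so $c'$ is arbitrary.
\end{proof*}

\section{The renormalised stress tensor}\label{sec:stress}

We will define the stress tensor through the heat kernel, because this makes its dependence on the metric accessible. Adding $\frac12g_{ab}\varphi P\varphi$ to the classical stress tensor of (\ref{eq:KG}) gives
\[
\mathcal{T}_{ab}(\varphi)=\nabla_a\varphi\nabla_b\varphi-\tfrac14g_{ab}\Box\varphi^2+\xi(R_{ab}-\mathcal{D}_{ab})\varphi^2\,,\qquad
\mathcal{D}_{ab}:=\nabla_a\nabla_b-g_{ab}\Box\,.
\]
For arbitrary functions $\varphi$ and $u$ one computes
\begin{align}
\nabla^a\mathcal{T}_{ab}&=\tfrac12(\varphi\nabla_bP^0\varphi-P^0\varphi\,\nabla_b\varphi)\,,&\tr\mathcal{T}&=\varphi P^0\varphi+3(\xi-\tfrac16)\Box\varphi^2\,,\label{eq:Tid}\\
\nabla^a\mathcal{D}_{ab}u&=R_{ab}\nabla^au\,,&\tr\mathcal{D}u&=3Au\,.\label{eq:Did}
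\end{align}
By polarisation $\mathcal{T}$ acts on symmetric kernels, and we set $\Theta_\tau[g]:=\mathcal{T}e^{-\tau P^0}$. This tensor is divergence free by (\ref{eq:Tid}), and $\Theta_1[g/\tau]=\tau^2\Theta_\tau[g]$. For a complete Riemannian metric with $\inf\operatorname{spec}P>0$ we define
\begin{equation}\label{eq:defT}
T[g]:=\fp\int_0^\infty e^{-m^2\tau}\Theta_\tau[g]\,\mathrm{d}\tau+\alpha_1g+\alpha_2G+\alpha_3I+\alpha_4J\,.
\end{equation}
The finite part is obtained by integrating over $\tau>\tau_0$, discarding multiples of $\tau_0^{-2}$, $\tau_0^{-1}$ and $\log\tau_0$, and letting $\tau_0\to0$. The $\alpha_i\in\mathbb{R}$ are renormalisation constants. The conserved tensors $I$ and $J$ are the variational derivatives of $\int R^2$ and $\int R_{ab}R^{ab}$, with the conventions of \cite{Sanders2022}. Up to terms which are quadratic in the curvature,
\begin{equation}\label{eq:IJ}
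I=2\mathcal{D}\tr G+\ldots\,,\qquad J=-AG+\mathcal{D}\tr G+\ldots\,.
\end{equation}

For smooth $g$, (\ref{eq:defT}) is the usual point-split stress tensor of the Green's function $P^{-1}=\int_0^\infty e^{-\tau P}\mathrm{d}\tau$, with its full renormalisation freedom \cite{Moretti1999,HM}. To recall why, integrate the first three terms of the heat kernel expansion over $0<\tau<1$. The result differs from the Hadamard parametrix by a $C^2$ kernel whose two-jet on the diagonal is a local curvature polynomial. The two prescriptions then differ by a conserved local tensor with at most four derivatives of the metric, i.e.\ by a change of the $\alpha_i$.

By symmetry $T[\gH]$ is a multiple of $\gH$. We fix $\alpha_1$ by the condition
\begin{equation}\label{eq:norm}
T[\gH]=0\,.
\end{equation}
This means that the vacuum energy has been absorbed in $\Lambda$, so that $\Lambda=-3$ is the renormalised cosmological constant. The constants $\alpha_2,\alpha_3,\alpha_4$ remain free.

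Our plan is to subtract from $\Theta_1$ a covariant expression which has the same linearisation in flat space. Consider the entire functions
\begin{align}
f(z)&:=\int_0^1e^{-\lambda(1-\lambda)z}\mathrm{d}\lambda\,,& q&:=\big(\tfrac14-\xi\big)f+\frac{f-1}{2z}\,,\notag\\
\psi_2&:=\xi+\frac{f-1}{z}\,,&\psi_0&:=-q+zq'+3\big(\xi-\tfrac16\big)zq\,.\label{eq:psi}
\end{align}
The functions $f$ and $q$ are familiar from \cite{BV}. From $f=1-\frac z6+\frac{z^2}{60}-\ldots$ we get
\begin{equation}\label{eq:psi0}
\psi_2(0)=\psi_0(0)=\xi-\tfrac16\,,\qquad\psi_2'(0)=\tfrac1{60}\,,\qquad\psi_0'(0)=-3\big(\xi-\tfrac16\big)^2\,,
\end{equation}
so $\psi_1:=(\psi_0-\psi_2)/(3z)$ is entire as well. In the sector $|\arg z|\le\frac\pi3$ we have $f=O(|z|^{-1})$ and $f'=O(|z|^{-2})$. Hence $\psi_0$ is bounded there, while $\psi_2-\xi$ and $\psi_1$ are $O(|z|^{-1})$. By Lemma \ref{lem:ql},
\begin{equation}\label{eq:Phi}
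\Phi[g]:=(4\pi)^2\Theta_1[g]-\tfrac12g-\psi_2(A)G-\mathcal{D}\psi_1(A)\tr G
\end{equation}
is quasi-local of every order $s\in(2,3)$ and of every rate. The following lemma is proved in Appendix \ref{app:flat}.

\begin{lemma}\label{lem:flat}
$\Phi$ and its derivative $D\Phi$ vanish at the Euclidean metric on $\mathbb{R}^4$.
\end{lemma}

This has strong consequences at short distances, even for rough metrics.

\begin{lemma}\label{lem:small}
Let $2<s<3$ and let $\eta$ be small. For $g\in\mathcal{U}^s_\eta$ on $(X,g_0)$ or $(\mathbb{H}^4,\gH)$ we have
\[
\left|\tau^{-1}\Phi[g/\tau](x)-\Phi_0[g](x)\right|\le C\tau^{(s-2)/4}\,,\qquad0<\tau\le1\,,
\]
where $\Phi_0[g](x)$ is a bounded holomorphic function of the two-jet of $g$ at $x$.
\end{lemma}
\begin{proof*}
By (Q1) we only need to consider small $\tau$. We use normal coordinates $y$ of the background at $x$ and we let $\Gamma$ denote the Christoffel symbols of $g$ at $y=0$. The pull-back $\hat g$ of the constant metric $g(0)$ under $y\mapsto y+\frac12\Gamma(y,y)$ has the same one-jet at $0$ as $g$. Thus $h:=g-\hat g=h_2+O(|y|^s)$, where $h_2$ is a homogeneous quadratic polynomial which depends holomorphically on the two-jet of $g$.

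Set $\lambda:=\sqrt\tau$ and $L:=\log^2\lambda$. In rescaled coordinates $g/\tau$ has the components $g(\lambda y)$. Fix a cut-off $\chi$ on $\mathbb{R}^4$ which equals $1$ for $|y|\le1$ and vanishes for $|y|\ge2$. On all of $\mathbb{R}^4$ we define
\[
\phi_\lambda(y):=y+\tfrac\lambda2\chi\big(\tfrac{y}{2L}\big)\Gamma(y,y)\,,\qquad
\hat g_\lambda:=(D\phi_\lambda)^Tg(0)D\phi_\lambda\,,\qquad h_\lambda(y):=\chi\big(\tfrac yL\big)h(\lambda y)\,.
\]
Then $\hat g_\lambda+h_\lambda=g(\lambda y)$ for $|y|\le L$. By (Q2) the components of $\tau\Phi[g/\tau](x)$ in the original coordinates equal $\Phi[\hat g_\lambda+h_\lambda](0)+O(e^{-L})$. Furthermore,
\[
\|\hat g_\lambda-g(0)\|_s\le C\lambda L\,,\qquad\|h_\lambda\|_s\le C(\lambda L)^2\,,\qquad
\big\|h_\lambda-\lambda^2\chi\big(\tfrac\cdot L\big)h_2\big\|_s\le C(\lambda L)^s\,.
\]
When $g(0)$ and $\Gamma$ are real, $\hat g_\lambda$ is isometric to the Euclidean metric, so $\Phi[\hat g_\lambda]=0$ and $D\Phi[\hat g_\lambda]=0$ by Lemma \ref{lem:flat}. By the identity theorem this remains true for complex $g(0)$ and $\Gamma$. Taylor's formula and Cauchy's estimates now give
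\[
\Phi[\hat g_\lambda+h_\lambda](0)=\lambda^4Q_L+O\big((\lambda L)^{s+2}\big)\,,\qquad
Q_L:=\tfrac12D^2\Phi[g(0)]\Big(\chi\big(\tfrac\cdot L\big)h_2,\chi\big(\tfrac\cdot L\big)h_2\Big)(0)\,.
\]
By (Q2) and Cauchy's estimates, $|Q_{L'}-Q_L|\le CL^4e^{-L}$ for $L\le L'\le2L$. Hence $Q_L$ converges to a limit $\Phi_0[g](x)$, with an error $O(L^4e^{-L})$. The lemma follows, because $e^{-L}$ vanishes faster than any power of $\lambda$.
\end{proof*}

We can now prove the decomposition announced in the introduction. For the rest of the paper we fix
\[
\gamma:=\tfrac1{20}\,,
\]
and $k$ denotes an integer with $k\ge4$.

\begin{theorem}\label{thm:structure}
There are entire functions $F_0,F_1,F_2$, which are real on $\mathbb{R}$ and satisfy $F_0=F_2+3zF_1$, and a natural tensor $N$ with the following properties.
\begin{enumerate}
\item On $(X,g_0)$ and $(\mathbb{H}^4,\gH)$, $N$ is quasi-local of every order $s\in(2,3)$ and every rate $c<2\nu$.
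\item For small $\eta$ and real $g\in\mathcal{U}^{k+2+\gamma}_\eta$ the tensor $T[g]$ exists, it is divergence free, and
\begin{equation}\label{eq:structure}
T[g]=-\mathcal{F}_gE[g]+N[g]\,,\qquad\mathcal{F}_gS:=F_2(A)S+\mathcal{D}F_1(A)\tr S\,.
\end{equation}
\item As $z\to\infty$ with $|\arg z|\le\frac\pi3$ we have, for some $d_0,d_2\in\mathbb{R}$,
\begin{equation}\label{eq:Fasym}
F_2=\frac{z\log z}{960\pi^2}+d_2z+O(\log|z|)\,,\qquad
F_0=-\frac{3(\xi-\frac16)^2}{16\pi^2}z\log z+d_0z+O(\log|z|)\,.
\end{equation}
When $\xi=\frac16$ we have $d_0=-b$, where $b:=\frac{1}{2880\pi^2}+6\alpha_3+2\alpha_4$.
\end{enumerate}
\end{theorem}
\begin{proof*}
Evaluating (\ref{eq:Phi}) at $g/\tau$ gives
\begin{equation}\label{eq:scaled}
(4\pi)^2\Theta_\tau[g]=\tfrac12\tau^{-3}g+\tau^{-2}\psi_2(\tau A)G+\tau^{-1}\mathcal{D}\psi_1(\tau A)\tr G+\tau^{-2}\Phi[g/\tau]\,.
\end{equation}
On $\overline\Omega$ we have $\psi_2(\tau z)=\psi_2(0)+\tau z\psi_2'(0)+O(|\tau z|^{3/2})$ and $\psi_1(\tau z)=\psi_1(0)+O(|\tau z|^{1/2})$. Since $G\in C^{4+\gamma}$, Lemmas \ref{lem:calc} and \ref{lem:small} show that $\Theta_\tau$ is a combination of $\tau^{-3}$, $\tau^{-2}$ and $\tau^{-1}$, up to a remainder whose supremum norm is integrable at $\tau=0$. The finite part in (\ref{eq:defT}) therefore exists as a uniform limit. It is divergence free, because every $\Theta_\tau$ is.

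We define
\[
F_j(z):=l_jz-\frac{1}{(4\pi)^2}\fp\int_0^1e^{-m^2\tau}\psi_j(\tau z)\frac{\mathrm{d}\tau}{\tau^2}\,,\qquad j=0,2\,,
\]
with $l_2:=\alpha_4$ and $l_0:=-6\alpha_3-2\alpha_4$, and we set $F_1:=(F_0-F_2)/(3z)$. Then $-\mathcal{F}_gG$ accounts for the contribution of the two middle terms of (\ref{eq:scaled}) from $0<\tau<1$, and for the terms displayed in (\ref{eq:IJ}). As $\mathcal{F}_gg=F_2(0)g$, Equation (\ref{eq:structure}) holds with
\[
N[g]:=\frac{1}{(4\pi)^2}\int_0^1\left(e^{-m^2\tau}\Phi[g/\tau]-\tau\Phi_0[g]\right)\frac{\mathrm{d}\tau}{\tau^2}+\mathcal{T}\big(P^{-1}e^{-P}\big)+N_{\mathrm{loc}}[g]\,,
\]
where $N_{\mathrm{loc}}$ is a polynomial in the metric, its inverse and the Riemann tensor. The last two terms are quasi-local by Lemma \ref{lem:ql}. The integral satisfies (Q1) by Lemma \ref{lem:small}. In the situation of (Q2) the terms with $\Phi_0$ cancel, and $g/\tau$ and $g'/\tau$ agree on a ball of radius $L/\sqrt\tau$. The two integrals therefore differ by at most $C\int_0^1\tau^{-3}e^{-cL/\sqrt\tau}\mathrm{d}\tau\le C'e^{-cL}$.

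For the last item we use that $\psi_j$ is bounded in the sector, so
\[
\int_0^1\big(\psi_j(\tau z)-\psi_j(0)-\tau z\psi_j'(0)\big)\frac{\mathrm{d}\tau}{\tau^2}
=z\int_0^z\big(\psi_j(\zeta)-\psi_j(0)-\zeta\psi_j'(0)\big)\frac{\mathrm{d}\zeta}{\zeta^2}
=-\psi_j'(0)z\log z+\mathrm{const}\cdot z+O(1)\,.
\]
The factor $e^{-m^2\tau}-1$ contributes $O(\log|z|)$, and (\ref{eq:Fasym}) follows from (\ref{eq:psi0}). When $\xi=\frac16$ we have $\tau^{-2}\psi_0(\tau z)=\partial_\tau(q(\tau z)/\tau)$. The finite part of its integral is $q(z)-zq'(0)=q(z)+\frac{z}{180}$, which gives $d_0=-b$.
\end{proof*}
The number $b$ is the coefficient of $\Box R$ in the trace anomaly of the conformally coupled field.

\begin{proposition}\label{prop:N}
Let $0\le\delta<\min(p,2\nu)$. Then $h\mapsto N[g_0+h]$ is a bounded holomorphic map from a ball around $0$ in $C^{k+2+\gamma}_\delta$ to $C^k_\delta$.
\end{proposition}
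\begin{proof*}
We first show that $\nabla^jN$, $j\le k$, is quasi-local of order $k+2+\gamma$ and of every rate $c<2\nu$. In normal coordinates at $x$ consider the diffeomorphisms $\phi_y(x'):=x'+\chi(x')y$, where $y\in\mathbb{R}^4$ is small and $\chi$ is a fixed cut-off which equals $1$ near $x$. By naturality $N[g](x+y)=N[\phi_y^*g](x)$ in components. (This extends from real to complex $g$ by the identity theorem.) The map $y\mapsto\phi_y^*g$ is of class $C^k$ with values in $C^{2+\gamma/2}$. By the chain rule $N[g]$ is of class $C^k$, and its derivatives at $x$ are finite sums of terms
\[
D^nN[g](h_1,\ldots,h_n)(x)\,,
\]
where the $h_i$ are $y$-derivatives of $\phi_y^*g$ at $y=0$. These are linear in $g$, supported near $x$ and bounded in $C^{2+\gamma/2}$. Cauchy's estimates now give (Q1). They also give (Q2), when applied to the difference of $N[g+\sum\zeta_ih_i](x)$ and $N[g'+\sum\zeta_ih_i](x)$ as a function of the $\zeta_i$.

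Choose $c\in(\delta,2\nu)$. By Lemma \ref{lem:shell} and (\ref{eq:rho}),
\[
|\nabla^jN[g_0+h]-\nabla^jN[g_0]|(x)\le C\rho(x)^\delta\|h\|_{C^{k+2+\gamma}_\delta}\,.
\]
To estimate $N[g_0]$ near the boundary we use (\ref{eq:hyp}) with a large $C_1$. The metric $g':=\gH+\chi_{L_x-1}(g_0-\gH)$ on $\mathbb{H}^4$ is then close to $\gH$, and it agrees with $g_0$ on $B_{L_x-1}(x)$. We have $N[\gH]=0$ by (\ref{eq:norm}). Hence (Q2) and Lemma \ref{lem:shell} yield
\[
|\nabla^jN[g_0]|(x)\le Ce^{-cL_x}+C\sum_{n=0}^\infty e^{-cn}\min\big(1,\rho(x)e^n\big)^p\le C'\rho(x)^\delta\,.
\]
Our map is thus bounded with values in $C^k_\delta$. It is holomorphic, because all its point evaluations are.
\end{proof*}

\section{Solving the semi-classical Einstein equation}\label{sec:SEE}

By Theorem \ref{thm:structure} the Riemannian form of (\ref{eq:SEE}) can be written in two equivalent ways,
\begin{equation}\label{eq:Riem}
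E[g]=\epsilon T[g]\qquad\Longleftrightarrow\qquad(1+\epsilon\mathcal{F}_g)E[g]=\epsilon N[g]\,.
\end{equation}
The behaviour of $1+\epsilon\mathcal{F}_g$ depends on the sign of $F_0$ at large $z$.

\begin{definition}
We speak of the \emph{coercive case} when $\xi=\frac16$ and $b<0$. We speak of the \emph{resonant case} when $\xi\neq\frac16$, or when $\xi=\frac16$ and $b>0$.
\end{definition}
Only the case $\xi=\frac16$, $b=0$ is left out. In this section and the next we make the following assumption.
\begin{enumerate}
\item[(H)] $(X,g_0)$ is a non-degenerate Poincar\'e-Einstein manifold satisfying (\ref{eq:nu}), and $0<\delta<\min(p,2\nu)$. In the resonant case we assume in addition that $g_0$ is given by (\ref{eq:SAdS}) and that $\delta<\frac32$.
\end{enumerate}
In this section $\|\cdot\|_s$ denotes the norm of $C^s_\delta$. We apply Lemma \ref{lem:calc} with $s_*=k+\gamma$, choosing one value of $\mu$ for the weighted and the unweighted spaces. Constants are independent of $\epsilon$.

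\begin{lemma}\label{lem:symbols}
For small $\epsilon>0$ we have $|1+\epsilon F_2(z)|\ge c(1+\epsilon|z|)$ on $\overline\Omega$, with $c>0$. In the coercive case the same holds for $F_0$. In the resonant case there is an $m_*>0$, with $m_*^2\le C/\epsilon$ and $m_*\to\infty$ as $\epsilon\to0$, such that $1+\epsilon F_0(m_*^2)=0$ and
\[
F_*(z):=\frac{z-m_*^2}{1+\epsilon F_0(z)}
\]
is holomorphic near $\overline\Omega$, with $|F_*|\le C/\epsilon$ on $\overline\Omega$.
\end{lemma}
\begin{proof*}
Let $\Omega':=\overline\Omega\cap\{\operatorname{Re}z\ge z_0\}$ for a large fixed $z_0$. On $\overline\Omega\setminus\Omega'$ we have $|1+\epsilon F_j|\ge\frac12$ for small $\epsilon$, which suffices there. On $\Omega'$, (\ref{eq:Fasym}) gives $|\arg F_2|\le\frac\pi3$ and $|F_2|\ge c|z|$, and likewise for $F_0$ in the coercive case. This proves the first two claims.

In the resonant case (\ref{eq:Fasym}) and Cauchy's estimate give $\operatorname{Re}F_0'\le-c<0$ on $\Omega'$. Hence $\epsilon F_0(m_*^2)=-1$ at a real point $m_*^2\in\Omega'$ of the stated size. Because $\Omega'$ is convex, $|1+\epsilon F_0(z)|=\epsilon|F_0(z)-F_0(m_*^2)|\ge c\epsilon|z-m_*^2|$ on $\Omega'$.
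\end{proof*}

The zero $m_*^2$ is the tachyon mentioned in the introduction. It lies in the continuous spectrum of $A$, so $1+\epsilon\mathcal{F}_g$ has no bounded inverse. Fortunately a right inverse suffices.

\begin{proposition}\label{prop:Q}
Let $\epsilon$ be small and $\|g-g_0\|_{k+2+\gamma}<\epsilon^{2/3}$. In the resonant case restrict attention to metrics and tensors which are invariant under $O(2)\times O(3)$. Then $1+\epsilon\mathcal{F}_g$ has a right inverse
\[
\mathcal{Q}_g:C^{k-\gamma}_\delta\to C^{k+\gamma}_\delta\,,\qquad\|\mathcal{Q}_g\|\le C\epsilon^{-2/3}\,,
\]
which is holomorphic in $g$ and real for real $g$. In the coercive case this holds for $g$ in a ball of fixed radius, and $1+\epsilon\mathcal{F}_g$ is injective on $C^{k+\gamma}_\delta$.
\end{proposition}
\begin{proof*}
By (\ref{eq:Did}) the trace of the equation $(1+\epsilon\mathcal{F}_g)S=Y$ is
\begin{equation}\label{eq:trace}
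(1+\epsilon F_0(A))u=\tr Y\,,
\end{equation}
with $u=\tr S$. Conversely, suppose that $u$ solves (\ref{eq:trace}) and put
\begin{equation}\label{eq:S}
S:=(1+\epsilon F_2(A))^{-1}\big(Y-\epsilon\mathcal{D}F_1(A)u\big)\,.
\end{equation}
Then $(1+\epsilon F_2(A))\tr S=\tr Y-\epsilon(F_0-F_2)(A)u=(1+\epsilon F_2(A))u$. Hence $\tr S=u$ and $(1+\epsilon\mathcal{F}_g)S=Y$.

We claim that (\ref{eq:trace}) has a solution, linear in $Y$ and holomorphic in $g$, with
\begin{equation}\label{eq:ubound}
\epsilon\|u\|_{k+2-2\gamma}\le C\epsilon^{-(1+\gamma)/2}\|Y\|_{k-\gamma}\,.
\end{equation}
In the coercive case this follows from Lemma \ref{lem:calc}, because $|1+\epsilon F_0|^{-1}\le C\epsilon^{-1}\langle z\rangle^{-1}$. Here $u$ and $S$ are unique, and $g$ may range over a fixed ball.

In the resonant case we use Lemma \ref{lem:radial}. It provides a right inverse $\mathcal{R}:C^{k-2\gamma}_\delta\to C^{k+2-2\gamma}_\delta$ of $A_{g_0}-m_*^2$ on invariant functions, with norm at most $Cm_*^{1+\gamma}\le C'\epsilon^{-(1+\gamma)/2}$. Since $\frac{1+\gamma}{2}<\frac23$, the operator
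\[
\mathcal{R}_g:=\mathcal{R}\big(1+(A_g-A_{g_0})\mathcal{R}\big)^{-1}
\]
is a right inverse of $A_g-m_*^2$ with the same bound. Then $u:=\mathcal{R}_gF_*(A)\tr Y$ satisfies (\ref{eq:ubound}). It solves (\ref{eq:trace}), because $1+\epsilon F_0=F_*^{-1}\cdot(z-m_*^2)$, where $F_*^{-1}$ is entire and grows at most logarithmically on $\overline\Omega$.

The function $F_1$ also grows at most logarithmically, so (\ref{eq:ubound}) and Lemma \ref{lem:calc} give
\[
\|Y-\epsilon\mathcal{D}F_1(A)u\|_{k-3\gamma}\le C\epsilon^{-(1+\gamma)/2}\|Y\|_{k-\gamma}\,.
\]
Finally, $|1+\epsilon F_2|^{-1}\le C(\epsilon\langle z\rangle)^{-5\gamma/2}$, so the first factor in (\ref{eq:S}) maps $C_\delta^{k-3\gamma}$ to $C_\delta^{k+\gamma}$ with norm at most $C\epsilon^{-5\gamma/2}$. The total loss is $\epsilon^{-1/2-3\gamma}\le\epsilon^{-2/3}$.
\end{proof*}

We fix the gauge in the manner of DeTurck, as in \cite{GL,Lee}. Let
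\[
W^a[g]:=g^{bc}\big(\Gamma^a_{bc}(g)-\Gamma^a_{bc}(g_0)\big)\,,\qquad B_{ab}[g]:=-\nabla_{(a}W_{b)}+\tfrac12g_{ab}\nabla^cW_c\,,
\]
so that
\begin{equation}\label{eq:divB}
\dv B=\tfrac12(A-\Ric)W\,.
\end{equation}
The derivative of $E+B$ at $g_0$ is the trace reverse of $\frac12(\Delta_L+6)$. By (\ref{eq:Lee}) and the inverse function theorem there is a holomorphic map $S\mapsto\mathbf{g}(S)\in g_0+C^{k+2+\gamma}_\delta$, defined near $0\in C^{k+\gamma}_\delta$, which locally inverts $g\mapsto E[g]+B[g]$. It maps real tensors to real metrics and invariant tensors to invariant metrics. The maps for different values of $k$ agree near $0$.

\begin{theorem}\label{thm:main}
Assume (H). For all sufficiently small $\epsilon>0$ there is a complete Riemannian metric $g_\epsilon\in g_0+C^7_\delta$ with the following properties.
\begin{enumerate}
\item $P_{g_\epsilon}\ge\frac12\nu^2$, $W[g_\epsilon]=0$ and $E[g_\epsilon]=\epsilon T[g_\epsilon]$.
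\item $g_\epsilon$ is invariant under all isometries of $g_0$.
\item There are tensors $g_j\in\bigcap_nC^n_\delta$, $j\ge1$, such that for every $n$
\[
\Big\|g_\epsilon-\sum_{j=0}^n\epsilon^jg_j\Big\|_{C^n_\delta}=O(\epsilon^{n+1})\qquad\text{as }\epsilon\to0\,.
\]
\item In the coercive case there is an $\eta>0$, independent of $\epsilon$, such that $g_\epsilon$ is the only solution of (\ref{eq:Riem}) with $W[g]=0$ and $\|g-g_0\|_{C^7_\delta}<\eta$.
\end{enumerate}
\end{theorem}
\begin{proof*}
We will first solve the gauge fixed equation
\begin{equation}\label{eq:fixed}
(1+\epsilon\mathcal{F}_g)S=\epsilon N[g]\,,\qquad g=\mathbf{g}(S)\,,
\end{equation}
working with tensors which are invariant under the isometries of $g_0$.

For every $k$ the map $S\mapsto N[\mathbf{g}(S)]-\mathcal{F}_{\mathbf{g}(S)}S$ is holomorphic near $0$ from $C^{k+4+\gamma}_\delta$ to $C^{k+\gamma}_\delta$, by Proposition \ref{prop:N} and Lemma \ref{lem:calc}. Comparing powers of $\epsilon$ in $S=\epsilon(N-\mathcal{F}S)$ therefore determines a formal solution $\sum_{j\ge1}\epsilon^jS_j$. Its coefficients are real and invariant and lie in $\bigcap_nC^n_\delta$. We let $\sum\epsilon^jg_j$ be its image under $\mathbf{g}$.

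Fix $k\ge5$. The partial sum $\bar S:=\sum_{j=1}^k\epsilon^jS_j$ solves (\ref{eq:fixed}) up to an error $O(\epsilon^{k+1})$ in $C^k_\delta$. Consider the map
\begin{equation}\label{eq:map}
Z\mapsto\mathcal{Q}_g\Big(\epsilon N[g]-(1+\epsilon\mathcal{F}_g)\bar S\Big)\,,\qquad g=\mathbf{g}(\bar S+Z)\,,
\end{equation}
on the complex ball $\|Z\|_{k+\gamma}<\epsilon^k$. It is well defined and holomorphic, because $\|g-g_0\|_{k+2+\gamma}\le C\epsilon$ on this ball. The map $g\mapsto N[g]-\mathcal{F}_g\bar S$ is bounded and holomorphic from a fixed ball in $C^{k+2+\gamma}_\delta$ to $C^k_\delta$, and hence uniformly Lipschitz near $g_0$. The bracket in (\ref{eq:map}) is therefore $O(\epsilon^{k+1})$ in $C^k_\delta$. By Proposition \ref{prop:Q} the values of (\ref{eq:map}) are $O(\epsilon^{k+1/3})$ in $C^{k+\gamma}_\delta$. By Cauchy's estimate the derivative of (\ref{eq:map}) is $O(\epsilon^{1/3})$ on the closed ball of half the radius. For small $\epsilon$ we thus have a contraction of that ball, which preserves real tensors. Its fixed point gives a real solution $S=\bar S+Z$ of (\ref{eq:fixed}).

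Next we show that $W=0$ for $g=\mathbf{g}(S)$. Since $S=E+B$, Equations (\ref{eq:fixed}) and (\ref{eq:structure}) give $(1+\epsilon\mathcal{F}_g)B=\epsilon T-E$. The right-hand side is divergence free, so by (\ref{eq:Did})
\begin{equation}\label{eq:gauge}
(1+\epsilon F_2(A))\dv B=-\epsilon[\dv,F_2(A)]B-\epsilon\Ric\cdot\nabla F_1(A)\tr B\,.
\end{equation}
The commutator $\mathcal{C}:=[\dv,A]$ is a first order operator whose coefficients are the curvature and its first derivative. Write $F_2=\tilde F\cdot(z+2\mu)$, where $\tilde F$ grows logarithmically. By (\ref{eq:Dunford}),
\[
[\dv,F_2(A)]B=\tilde F(A)\mathcal{C}B+\frac{1}{2\pi i}\int_{\partial\Omega}\tilde F(z)R_z\,\mathcal{C}\,(A+2\mu)R_zB\,\mathrm{d}z\,.
\]
By (\ref{eq:res}) the norm of the integrand in $C^{2\gamma}_\delta$ is at most $C|\tilde F(z)|\langle z\rangle^{-1-\gamma/2}\|B\|_{1+3\gamma}$. The right-hand side of (\ref{eq:gauge}) is therefore bounded in $C^{2\gamma}_\delta$ by $C\epsilon\|B\|_{1+3\gamma}$. The operator $(1+\epsilon F_2(A))^{-1}$ maps $C^{2\gamma}_\delta$ to $C^{3\gamma}_\delta$ with norm at most $C\epsilon^{-\gamma}$. Moreover, $A-\Ric$ is a small perturbation of the second isomorphism in (\ref{eq:Lee}). Using (\ref{eq:divB}) we conclude that
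\[
\|W\|_{2+3\gamma}\le C\|\dv B\|_{3\gamma}\le C'\epsilon^{1-\gamma}\|W\|_{2+3\gamma}\,.
\]
For small $\epsilon$ this forces $W=0$. Hence $B=0$ and $E=\epsilon T$. Completeness and the bound on $P$ follow from $\|g-g_0\|_{k+2+\gamma}\le C\epsilon$.

For each $k\ge5$ and all $\epsilon$ below some $\epsilon_k$ we now have a solution within $\epsilon^k$ of $\sum_{j\le k}\epsilon^jg_j$ in $C^{k+2}_\delta$. We may assume that $\epsilon_k$ decreases to $0$ and that $\epsilon_k\|g_k\|_{C^k_\delta}\le2^{-k}$. Taking the $k$-th solution for $\epsilon_{k+1}\le\epsilon<\epsilon_k$ gives a family with the first three properties.

Finally, take $k=4$ in the coercive case. For a solution $g$ as in the last item, $S=E[g]$ is a fixed point of $S\mapsto\epsilon\mathcal{Q}_{\mathbf{g}(S)}N[\mathbf{g}(S)]$, by the injectivity in Proposition \ref{prop:Q}. This map is holomorphic and $O(\epsilon^{1/3})$ on a fixed ball. It is therefore a contraction of a smaller fixed ball, which proves uniqueness.
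\end{proof*}

Inserting the expansion into (\ref{eq:Riem}) shows that $\sum\epsilon^jg_j$ solves the semi-classical Einstein equation order by order. In particular, $g_1$ solves the linearised Einstein equation with source $T[g_0]$, as in York's procedure. The family $g_\epsilon$ thus has the perturbative dependence on $\hbar$ that Parker and Simon \cite{ParkerSimon} require of physical solutions.

\begin{remark}\label{rem:hair}
The uniqueness statement fails in the resonant case. By Appendix \ref{app:radial}, $A_{g_0}-m_*^2$ annihilates a real invariant function $u_0\neq0$ in $C_\delta^{k+2-2\gamma}$. Then $u_g:=u_0-\mathcal{R}_g(A_g-A_{g_0})u_0\neq0$ is annihilated by $A_g-m_*^2$. We may replace $u$ in (\ref{eq:S}) by $u+\zeta u_g$. For sufficiently small $\zeta\in\mathbb{R}$, depending on $\epsilon$, the modified map (\ref{eq:map}) is still a contraction and the gauge argument is unchanged. Different values of $\zeta$ give different metrics, because $g$ determines $\tr Z$ and hence $\zeta$.
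\end{remark}

\section{Properties of the solutions}\label{sec:properties}

To pass through the horizon we need the metric to be analytic. We will prove this by the parameter trick of Angenent \cite{Angenent} (see also \cite{EPS}), which is well suited to non-local equations.

\begin{proposition}\label{prop:analytic}
For small $\epsilon$ the metrics $g_\epsilon$ are real analytic.
\end{proposition}
\begin{proof*}
We fix $\epsilon$, take $k=4$ and use unweighted spaces. Let $g$ be any real solution of (\ref{eq:Riem}) near $g_\epsilon$ in $C^{k+2+\gamma}$, not necessarily invariant. By (\ref{eq:trace}) the function $u=\tr E[g]$ satisfies
\[
u=\epsilon(1+\epsilon F_0(A))^{-1}\tr N[g]\qquad\text{or}\qquad u=(A+m_*^2)^{-1}\big(\epsilon F_*(A)\tr N[g]+2m_*^2\tr E[g]\big)
\]
in the coercive and the resonant case, respectively. Both right-hand sides are holomorphic functions of $g\in C^{k+2+\gamma}$ with values in $C^{k+2-2\gamma}$. We insert them in (\ref{eq:S}), with $Y=\epsilon N[g]$ and $S=E[g]$. It follows that solutions satisfy
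\begin{equation}\label{eq:gain}
\Ric(g)=\mathcal{S}[g]\,,
\end{equation}
where $\mathcal{S}$ is holomorphic near $g_\epsilon$ from $C^{k+2+\gamma}$ to $C^{k+1+\gamma}$.

Fix $x\in X$ and an analytic chart around it. Let $\phi_y(x'):=x'+\chi(x')y$, where $\chi=1$ near $x$ and the small support of $\chi$ will be specified below. Because $g_0$ is analytic, $y\mapsto\phi_y^*g_0$ extends holomorphically to small $y\in\mathbb{C}^4$, with values in any $C^s$. For real $y$ the metric $g=\phi_y^*g_\epsilon$ solves (\ref{eq:Riem}), and its gauge vector with respect to $\phi_y^*g_0$ vanishes. Its Ricci tensor therefore equals $-\frac12g^{cd}\nabla^0_c\nabla^0_dg$ plus a rational expression in $g$, $\nabla^0g$ and the two-jet of $\phi_y^*g_0$, where $\nabla^0$ is the connection of $g_0$. For large $\mu'$ the operator $-g^{cd}\nabla^0_c\nabla^0_d+\mu'$ is an isomorphism from $C^{k+3+\gamma}$ to $C^{k+1+\gamma}$. Applying its inverse to (\ref{eq:gain}) we obtain
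\[
\phi_y^*g_\epsilon=\mathcal{K}(\phi_y^*g_\epsilon,y)\,,
\]
where $\mathcal{K}$ is holomorphic near $(g_\epsilon,0)\in C^{k+2+\gamma}\times\mathbb{C}^4$ with values in $C^{k+3+\gamma}$. In particular $g_\epsilon\in C^{k+3+\gamma}$, so $h_y:=\phi_y^*g_\epsilon-g_\epsilon$ tends to $0$ in $C^{k+2+\gamma}$ as $y\to0$.

Let $\tilde\chi$ be a fixed compactly supported cut-off which equals $1$ near $x$. The operator $1-\tilde\chi D_g\mathcal{K}(g_\epsilon,0)$ on $C^{k+2+\gamma}$ is a compact perturbation of the identity, and it does not depend on $\chi$. Its kernel is a finite dimensional space of continuous tensors. We can thus find points $x_1,\ldots,x_l\neq x$ such that no non-zero element of the kernel vanishes at all of them. We now choose the support of $\chi$ inside $\{\tilde\chi=1\}$ and away from these points. Then $h=h_y$ solves
\[
\Big(h-\tilde\chi\big(\mathcal{K}(g_\epsilon+h,y)-g_\epsilon\big),\ h(x_1),\ldots,h(x_l)\Big)=0\,.
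\]
The $h$-derivative of the left-hand side at $(0,0)$ is injective and Fredholm, so it has a bounded left inverse. After composing the equation with this left inverse we may apply the holomorphic implicit function theorem. The unique small solution is holomorphic in $y$, and for small real $y$ it equals $h_y$. Hence $g_\epsilon(x+y)=g_\epsilon(x)+h_y(x)$ is analytic in $y$.
\end{proof*}

When $(X,g_0)$ is a static black hole we can now form the Wick rotation $(M,g^L)$ of $g=g_\epsilon$, as in (\ref{eq:Wick}). Like every spacetime with an anti-de Sitter infinity, $M$ is not globally hyperbolic. By a Hadamard state on $M$ we mean a quasi-free state whose two-point distribution $\omega_2$ is a bisolution of (\ref{eq:KG}) of positive type and has the Hadamard form near the diagonal. The HHI state is the one obtained by continuing the integral kernel $\mathsf{G}$ of $P^{-1}$ on $L^2(X,g)$, which corresponds to Dirichlet conditions at infinity.

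The existence theorems of \cite{Sanders2015,Gerard} assume global hyperbolicity and a positive potential, so we include a construction. It follows the ideas of \cite{Jacobson,Sanders2015} and the Wick rotation in Gaussian time of \cite{GW}.

\begin{proposition}\label{prop:state}
Let $g$ be a complete, analytic and $O(2)$-invariant metric on $X=\mathbb{R}^2\times\mathcal{B}$ with $\inf\operatorname{spec}P>0$. For small $w_0$, $\mathsf{G}$ continues to a boost invariant Hadamard state $\omega$ on $M$. It is a KMS state at the Hawking temperature in each exterior region, and $\langle T^{\mathrm{ren}}\rangle_\omega$ is the Wick rotation of $T[g]$.
\end{proposition}
\begin{proof*}
The kernel $\mathsf{G}$ is analytic off the diagonal. For an analytic metric the Hadamard series $H=u/\sigma+v\log\sigma$ converges near the diagonal, with analytic and symmetric $u$ and $v$ \cite{Friedlander,Moretti2000}. Here $\sigma$ is half the squared geodesic distance. Applying $P$ to either argument of $\mathsf{G}-H$ gives an analytic function, so $\mathsf{G}-H$ is analytic by elliptic regularity.

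Let $\mathsf{r}$ be the reflection $x_2\mapsto-x_2$, with fixed surface $\Sigma$, and let $X_+:=\{x_2>0\}$. On $X_+$ the kernel $\mathsf{G}(\mathsf{r}x,x')$ is half the difference of the Neumann and the Dirichlet Green's functions, so it is of positive type \cite{JR}. Hence
\[
\mathsf{G}(\mathsf{r}x,x')=\langle\Xi(x),\Xi(x')\rangle
\]
for an analytic function $\Xi$ on $X_+$ with $P\Xi=0$, whose values span a dense subspace of a Hilbert space. By analyticity the same is true of its values on any open subset. Since $\mathsf{r}$ reverses rotations, the maps $\Xi(\vartheta,\cdot)\mapsto\Xi(\vartheta+\vartheta',\cdot)$ form a symmetric local semigroup. By the theorem of Klein and Landau \cite{KL} they are restrictions of $e^{-\vartheta'K}$ for a self-adjoint operator $K$. In particular $\partial_\vartheta\Xi=-K\Xi$.

We identify $\Sigma$ with $\{x_0=0\}\subset M$ and we let $\mathsf{t}$ be the Gaussian normal time of $\Sigma$ in $M$. Near $\Sigma$ the manifolds $M$ and $X$ are the real and the imaginary $\mathsf{t}$-slices of one complex metric, and $X_+$ corresponds to $\operatorname{Im}\mathsf{t}>0$. Consider two points near the same point of $\Sigma$, with real spatial coordinates and $\operatorname{Im}\mathsf{t}<0<\operatorname{Im}\mathsf{t}'$. Their difference is $\zeta-i\kappa\partial_{\mathsf{t}}$, with $\zeta$ real and $\kappa>0$. We have
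\[
2\sigma=\mathsf{q}(\zeta-i\kappa\partial_{\mathsf{t}},\zeta-i\kappa\partial_{\mathsf{t}})
\]
for an analytic bilinear form $\mathsf{q}$, which is close to $g^L$ and satisfies $\operatorname{Im}\mathsf{q}=O(\kappa)$. Fix a small $c>0$. If $|\operatorname{Re}\mathsf{q}(\zeta,\partial_{\mathsf{t}})|\ge c(|\zeta|+\kappa)$, then $|\operatorname{Im}\sigma|\ge c'\kappa^2$, and $\operatorname{Im}\sigma$ has the sign of $-\operatorname{Re}\mathsf{q}(\zeta,\partial_{\mathsf{t}})$. Otherwise $\operatorname{Re}\sigma\ge c'\kappa^2$. Thus $\sigma$ avoids $(-\infty,0]$, and $\mathsf{G}$ continues holomorphically to these points, with growth $O(\kappa^{-2})$. The boundary value of $H$ is the Lorentzian Hadamard parametrix, with its usual $i0$-prescription.

By Cauchy's estimates for the continued kernel, the Taylor series of $\Xi$ in $\mathsf{t}$ converge on all discs inside a small half-disc $\{\operatorname{Im}\mathsf{t}>0\}$. So $\Xi$ continues to this half-disc, with $\|\Xi\|\le C/\operatorname{Im}\mathsf{t}$, locally uniformly on $\Sigma$. Its boundary value $\Xi^L$ is a vector-valued distribution on a neighbourhood $\mathcal{O}$ of $\Sigma$ in $M$, and it solves (\ref{eq:KG}). The bisolution
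\[
\omega_2(x,x'):=\langle\Xi^L(x),\Xi^L(x')\rangle
\]
is of positive type. Near the diagonal it is the sum of the Hadamard parametrix and the continuation of $\mathsf{G}-H$. Near the other points of $\Sigma\times\Sigma$ it is analytic and symmetric, so its anti-symmetric part has the canonical Cauchy data on $\Sigma$.

The identity $\partial_\vartheta\Xi=-K\Xi$, tested against vectors in the domain of $K$, continues to $\partial_t\Xi^L=iK\Xi^L$. We may take $\mathcal{O}=\{|x_0|<l(w)\}$ for a positive continuous function $l$. If $w_0$ is small, then every boost orbit in $M$ meets $\mathcal{O}$ in a non-empty connected set. Hence $\Xi^L$ has a unique extension to $M$ on which the boosts act by $e^{itK}$. This extends $\omega_2$ to an invariant Hadamard state on $M$.

In the right exterior region $\Xi^L(t,\cdot)=\lim_{\vartheta\to0^+}e^{itK}\Xi(\vartheta,\cdot)$, because both sides solve (\ref{eq:KG}), transform in the same way under boosts, and take their Cauchy data from the traces of $\Xi$ on $\Sigma$. There $\omega_2$ is thus the boundary value at $\vartheta=i(t-t')$ of $\mathsf{G}$, continued in the angle difference to the strip $0<\operatorname{Re}\vartheta<2\pi$. The $2\pi$-periodicity and the symmetry of $\mathsf{G}$ give the KMS condition at inverse temperature $2\pi$. The left region follows by reflection.

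Finally, near $\Sigma$ the tensors $\langle T^{\mathrm{ren}}\rangle_\omega$ and $T[g]$ are obtained from the analytic function $\mathsf{G}-H$ by the same local formula, so one is the continuation of the other. Boost invariance extends this to all of $M$.
\end{proof*}

We have arrived at our main result.

\begin{theorem}\label{thm:BH}
Let $(X,g_0)$ be a static black hole, assume (H) and let $\epsilon>0$ be sufficiently small. Then the Wick rotation $(M,g^L_\epsilon)$ of $g_\epsilon$ is a real analytic spacetime with a bifurcate Killing horizon and two static exterior regions, which have the same conformal infinity as those of $g_0$. Together with its HHI state it solves the semi-classical Einstein equation (\ref{eq:SEE}) at every point of $M$.

In particular, let $r_+\neq1/\sqrt3$ and $m^2-12\xi>-\frac94$, and let $\alpha_2,\alpha_3,\alpha_4$ be arbitrary, with $b\neq0$ if $\xi=\frac16$. Then for all sufficiently small $\epsilon$ there is a spherically symmetric black hole solution of (\ref{eq:SEE}) with Hawking temperature $(1+3r_+^2)/(4\pi r_+)$. Its symmetry spheres just behind the future horizon are trapped.
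\end{theorem}
\begin{proof*}
The first part combines Theorem \ref{thm:main} with Propositions \ref{prop:analytic} and \ref{prop:state}. The conformal infinity is unchanged, because $g_\epsilon-g_0\in C^7_\delta$ with $\delta>0$. In the second part (H) holds for small $\delta$, by Section \ref{sec:BH}. The temperature is the inverse length of the $\vartheta$-circle in the conformal boundary, when the sphere has unit radius, so it is unchanged too. For $g_0$ the area radius satisfies $\mathrm{d}r/\mathrm{d}w>0$ at $w=0$, and this persists for $g_\epsilon$ because $g_\epsilon\to g_0$ in $C^2$. Behind the future horizon $w$ decreases along both future null normals of the spheres. Both null expansions are therefore negative when $w_0$ is small.
\end{proof*}

\section{Discussion}\label{sec:discussion}

We have shown that a black hole in equilibrium with its own Hawking radiation exists as an exact solution of semi-classical gravity in four dimensions. The mechanism differs from that in Einstein's static universe \cite{Sanders2022}, where the metric is prescribed and the state is adjusted. Here the state is determined by the metric, and it is the metric that has to respond. The higher derivative terms and the tachyon do not obstruct this response. They do affect its uniqueness, as Remark \ref{rem:hair} shows, and perturbation theory does not detect this.

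Several questions remain open. We have not treated the case $\xi=\frac16$, $b=0$, where the trace equation gains no derivatives, nor the black hole of minimal temperature. In the resonant case we used spherical symmetry only to construct the right inverse of Lemma \ref{lem:radial}, so a suitable high frequency resolvent estimate would remove this restriction. Our decay rate fixes the conformal boundary and the temperature, but we have not shown that the solutions have a finite mass. That would be the first step towards an exact first law of thermodynamics. Our solutions cover only a collar of the black hole interior, so they say nothing about the singularity. Finally, we make no claim about dynamical stability, which fails at the linear level already for Minkowski space \cite{GMMPS}.

\appendix

\section{The linearisation in flat space}\label{app:flat}

Here we prove Lemma \ref{lem:flat}. Let $e$ be the Euclidean metric and $\Psi[g]:=(4\pi)^2\Theta_1[g]-\frac12g$. We write $\langle\cdot\rangle$ for the average over $v\in\mathbb{R}^4$ with the density $\pi^{-2}e^{-|v|^2}$. Since $\langle v_av_b\rangle=\frac12e_{ab}$ we have $\Psi[e]=0$, and hence $\Phi[e]=0$. Denoting the derivative at $e$ in the direction $h$ by a dot, we must show that
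\begin{equation}\label{eq:lin}
\dot\Psi=\psi_2(A)\dot G+\mathcal{D}\psi_1(A)\tr\dot G\,.
\end{equation}
It suffices to do this for plane waves $h=\hat he^{i\ell\cdot x}$ with $z:=|\ell|^2>0$. Superposition then gives (\ref{eq:lin}) for test tensors. Approximation in $C^{s'}$ with $2<s'<s$ gives it for compactly supported $h\in C^s$, and (Q2) removes the restriction on the support.

A plane wave is the sum of a Lie derivative of $e$, a transverse traceless wave and a multiple of $e$. On Lie derivatives both sides of (\ref{eq:lin}) vanish, by naturality. For the other two types we write $\dot P^0e^{i\mathsf{p}\cdot x}=-\pi(\mathsf{p})e^{i(\mathsf{p}+\ell)\cdot x}$. By Duhamel's formula the derivative of the kernel of $e^{-P^0}$, taken with respect to Lebesgue measure, is
\begin{equation}\label{eq:Duhamel}
\int_0^1\mathrm{d}\lambda\int\frac{\mathrm{d}^4\mathsf{p}}{(2\pi)^4}\ \pi(\mathsf{p})\,e^{-|v|^2-\lambda(1-\lambda)z}\,e^{i(\mathsf{p}+\ell)\cdot x-i\mathsf{p}\cdot x'}\,,\qquad v:=\mathsf{p}+\lambda\ell\,.
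\end{equation}

If $h$ is transverse and traceless, then $\dot R=0$, $\dot G=\dot{\Ric}=\frac z2h$ and the volume form is unchanged. We have $\pi=\hat h^{cd}\mathsf{p}_c\mathsf{p}_d=\hat h^{cd}v_cv_d$, so (\ref{eq:Duhamel}) vanishes on the diagonal. Using $\langle v_av_b\hat h^{cd}v_cv_d\rangle=\frac12\hat h_{ab}$, the term $\nabla_a\varphi\nabla_b\varphi$ of $\mathcal{T}$ contributes $\frac12fh$ to $\dot\Psi$. The term $\xi R_{ab}\varphi^2$ contributes $\frac12\xi zh$. Hence
\[
\dot\Psi=\tfrac12(f+\xi z-1)h=\psi_2(z)\dot G\,.
\]

If $h=2ue$ with $u=e^{i\ell\cdot x}$, then $\dot R=6zu$ and $\pi=2|\mathsf{p}|^2-2\ell\cdot\mathsf{p}-6\xi z$. The volume form contributes $-4u$ to the derivative of $(4\pi)^2e^{-P^0}(x,x)$, which therefore equals
\[
-4u+u\int_0^1\left(4+2\lambda^2z+2\lambda z-6\xi z\right)e^{-\lambda(1-\lambda)z}\mathrm{d}\lambda
=u\left(4(f-1)+(2-6\xi)zf+2zf'\right)\,.
\]
Integrating the $\lambda$-derivative of $(1-2\lambda)e^{-\lambda(1-\lambda)z}$ gives $4zf'=2-2f-zf$. The last expression thus equals $q(z)\dot R$. By scaling, the derivative of $(4\pi)^2e^{-\tau P^0}(x,x)$ is $\tau^{-1}q(\tau z)\dot R$. By (\ref{eq:Tid}) we have
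\[
\tr\Theta_\tau=\Big(-\partial_\tau+3\big(\xi-\tfrac16\big)\Box\Big)e^{-\tau P^0}(x,x)\,,
\]
so $\tr\dot\Psi=-\psi_0(z)\dot R=\psi_0(z)\tr\dot G$. This is also the trace of the right-hand side of (\ref{eq:lin}), because $\psi_0=\psi_2+3z\psi_1$. By rotational symmetry both sides of (\ref{eq:lin}) are combinations of $ue_{ab}$ and $u\ell_a\ell_b$. Both are divergence free, so they are determined by their traces. This completes the proof.

\section{The radial Helmholtz equation}\label{app:radial}

Consider the metric (\ref{eq:SAdS}) and let $\varrho$ be the distance to the axis, so that $\rho$ is comparable to $e^{-\varrho}$. Invariant functions depend only on $\varrho$, and
\[
Au=-u''-\mathsf{k}u'\,,\qquad\mathsf{k}:=\frac{\mathsf{a}'}{\mathsf{a}}=\frac{3r^2+2-3\mathsf{M}/r}{r\sqrt V}>0\,,\qquad\mathsf{a}:=r^2\sqrt V\,.
\]
For $\varrho\ge1$ the density $\mathsf{a}$ is comparable to $e^{3\varrho}$, and $\mathsf{k}$ and $\mathsf{k}'$ are bounded. The identity
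\[
r^2V(\mathsf{k}^2-9)=3r^2+(2-3\mathsf{M}/r)^2
\]
shows that $\Box\varrho=\mathsf{k}\ge3$. For every real test function we thus have $3\int u^2\le-2\int u\,\partial_\varrho u\le2\|u\|_{L^2}\|\nabla u\|_{L^2}$. Hence $A\ge\frac94$ and $\nu^2=\frac94+m^2-12\xi$, as claimed in Section \ref{sec:BH}.

\begin{lemma}\label{lem:radial}
Let $0<\delta<\frac32$ and $s=k-2\gamma$. For large $m_*$ the operator $A-m_*^2$ on invariant functions has a real right inverse $\mathcal{R}:C^s_\delta\to C^{s+2}_\delta$ with $\|\mathcal{R}\|\le Cm_*^{1+\gamma}$. It also has a non-trivial kernel in $C^{s+2}_\delta$.
\end{lemma}
\begin{proof*}
All norms carry the weight $\rho^\delta$, and $\|\cdot\|_0$ is the weighted supremum norm. Let $u=\mathcal{V}y$ be the solution of $(A-m_*^2)u=y$ with $u(0)=u'(0)=0$. Because $\mathsf{k}>0$, the quantity $(|u'|^2+m_*^2|u|^2)^{1/2}$ has derivative at most $|y|$. It is therefore bounded by $C\|y\|_0$ for $\varrho\le1$. For $\varrho\ge1$ the function $\tilde u:=\mathsf{a}^{1/2}u$ solves
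\[
\tilde u''+m_*^2\tilde u=\big(\tfrac12\mathsf{k}'+\tfrac14\mathsf{k}^2\big)\tilde u-\mathsf{a}^{1/2}y\,,
\]
so $\mathcal{E}:=(|\tilde u'|^2+m_*^2|\tilde u|^2)^{1/2}$ satisfies $\mathcal{E}'\le Cm_*^{-1}\mathcal{E}+Ce^{(3/2-\delta)\varrho}\|y\|_0$. For large $m_*$ Gronwall's lemma gives $\mathcal{E}\le Ce^{(3/2-\delta)\varrho}\|y\|_0$, i.e.
\[
\|\mathcal{V}y\|_0\le Cm_*^{-1}\|y\|_0\,.
\]
The same argument shows that the regular solution of the homogeneous equation with $u(0)=1$ is $O(\rho^\delta)$. These functions are weak solutions across the axis. By interior Schauder estimates the homogeneous solution lies in $C^{s+2}_\delta$, and so does $\mathcal{V}y$ when $y\in C^s_\delta$.

We now apply (\ref{eq:res}) to $(A+m_*^2)u=y+2m_*^2u$ and interpolate $\|u\|_s$ between $\|u\|_{s+2}$ and $\|u\|_0$. This gives
\begin{equation}\label{eq:V}
\|\mathcal{V}y\|_{s+2}\le C\big(\|y\|_s+m_*^{s+2}\|\mathcal{V}y\|_0\big)\le C'\big(\|y\|_s+m_*^{s+1}\|y\|_0\big)\,.
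\end{equation}
To reduce the loss we only apply $\mathcal{V}$ to the high frequency part of the data. Put $\mathsf{w}:=2A(A+m_*^2)^{-1}$, so that $(A-m_*^2)(A+m_*^2)^{-1}=\mathsf{w}-1$. Then
\[
\mathcal{R}:=-(A+m_*^2)^{-1}\sum_{j=0}^{k-1}\mathsf{w}^j+\mathcal{V}\mathsf{w}^k
\]
is a right inverse of $A-m_*^2$. By (\ref{eq:res}) its first term is uniformly bounded from $C^s_\delta$ to $C^{s+2}_\delta$. Repeated use of the second estimate in (\ref{eq:res}) gives $\|\mathsf{w}^ky\|_s\le C\|y\|_s$ and $\|\mathsf{w}^ky\|_\gamma\le Cm_*^{\gamma-s}\|y\|_s$. By (\ref{eq:V}) the second term therefore has norm at most $Cm_*^{1+\gamma}$.
\end{proof*}

\end{document}
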